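\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\fr}{\mathfrak}
\newcommand{\ee}{\mathsf e}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rn}[1]{|\!|\!|#1|\!|\!|}
\begin{document}

\title{Large Time Behavior of Fractional Diffusions and Their Bridges on Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the return density $p_T$ of fractional Brownian motion with Hurst parameter $H\in(1/4,1)$ on an arbitrary connected Lie group, as $T\to\infty$. On amenable groups the decay is either at most polynomial or of type $\exp(-T^{H/(1+H)})$, according to Varopoulos's condition on the roots. For $H\le 1/2$ it is exponential exactly on the non-amenable groups, so Kesten's criterion survives the loss of the Markov property. For $H>1/2$ the criterion fails on every non-amenable group. The decay is then of type $\exp(-T^{2H(3-2H)/(2H+1)})$ if and only if the noncompact semisimple part has a discrete series. We also describe how long fractional diffusion bridges manage to return.
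\end{abstract}

\section{Introduction}

Let $G$ be a connected Lie group with identity $\ee$, and let $V_1,\dots,V_n$ be a basis of its Lie algebra $\fr g$, viewed as left-invariant vector fields. Consider the equation
\begin{equation}\label{rde}
dy_t=\sum_{j=1}^nV_j(y_t)\,dw^j_t,\qquad y_0=\ee,
\end{equation}
and write $p_T$ for the density of $y_T$ at $\ee$.

When $w$ is Brownian motion and \eqref{rde} is of Stratonovich type, $p_T$ is the diagonal of the heat kernel. Its decay reflects the structure of $G$. It is exponential if and only if $G$ is non-amenable, which is the Lie group version of Kesten's theorem \cite{kes}. On amenable groups Varopoulos \cite{var1,var2} showed that it is either polynomial or of type $\exp(-T^{1/3})$. An algebraic condition, called (C), selects the second case.

We now let $w$ be fractional Brownian motion (FBM) with Hurst parameter $H\in(1/4,1)$. The solution of \eqref{rde} is the FBM on $G$ of Baudoin and Coutin \cite{bc}. Inahama \cite{ina} recently constructed bridges for equations driven by FBM on $\R^n$. He found the small-noise asymptotics of the bridges and of their normalizing constant, the density. By scaling, this is a small time theory. Our aim is the large time theory. We obtain the following orders, where $\gamma=2H(3-2H)/(2H+1)\in(2/3,1)$ for $H>1/2$.
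\begin{center}
\begin{tabular}{l|c|c}
order of $-\log p_T$ & $1/4<H\le1/2$ & $1/2<H<1$\\ \hline
amenable, not (C) & $O(\log T)$ & $O(\log T)$\\
amenable, (C) & $T^{H/(1+H)}$ & $T^{H/(1+H)}$\\
non-amenable, equal rank & $T$ & $T^\gamma$\\
non-amenable, unequal rank & $T$ & $\gg T^\gamma$ and $O\bigl(T/(\log T)^{1/H}\bigr)$
\end{tabular}
\end{center}
``Equal rank'' is Harish-Chandra's condition for the existence of a discrete series. Thus, for $H>1/2$, the decay is never exponential, and it distinguishes $SL(2,\R)$ from $SL(2,\mathbb C)$. Neither phenomenon occurs for Brownian motion.

The classical proofs rest on three tools, all of which depend on the Markov property.
\begin{enumerate}
\item[{\bf (a)}] The heat semigroup, whose norm on $L^2(G)$ gives upper bounds.
\item[{\bf (b)}] The Chapman--Kolmogorov formula, which gives lower bounds through the Cauchy--Schwarz inequality.
\item[{\bf (c)}] The parabolic Harnack inequality, which turns probabilities into densities.
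\end{enumerate}
In place of {\bf (a)}, we split off from $w$ a small part with independent blocks and condition on the rest. This leaves a product of random convolution operators. We replace {\bf (b)} by a Gaussian reverse H\"older inequality, and {\bf (c)} by Girsanov shifts which translate $y_T$ exactly.

\begin{remark}
Here is the heuristic origin of $\gamma$. Suppose that $w$ has a drift of size $v$ in an elliptic direction during $[0,T]$. This has probability about $\exp(-v^2T^{2-2H})$. In the rotating frame, the transversal noise is felt only at frequency $v$, where its spectral density $v^{1-2H}$ is small. Returning then costs only $\exp(-Tv^{1-2H})$. The two costs balance at $T^\gamma$. In unequal rank, every elliptic element commutes with a hyperbolic one, and the noise in that direction is not averaged out.
\end{remark}

Section \ref{sec.pre} collects background material. Section \ref{sec.den} compares $p_T$ with return probabilities and constructs the bridge. The main theorems are stated in Section \ref{sec.main}. Section \ref{sec.proof} treats amenable groups and the case $H\le1/2$. Section \ref{sec.young} treats non-amenable groups with $H>1/2$.

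\medskip\noindent{\bf Notation}
\begin{itemize}
\item We make $(V_j)$ orthonormal and identify $w$ with $\sum_jw^jV_j$. A nonzero quotient of $\fr g$ carries the quotient norm, for which the image of $w$ is again a standard FBM.
\item $d(x)$ is the left-invariant Riemannian distance from $\ee$ to $x$, and $B_\rho=\{d<\rho\}$. Densities refer to a left Haar measure $|\cdot|$.
\item We fix $U=\exp\{|\xi|<r_0\}$, where $r_0\le1/2$ and $\exp$ is an embedding near $\{|\xi|\le2r_0\}$. We also fix an open set $U'\ni\ee$ with $U'U'^{-1}\subset U$.
\item The positive constants $c,C$ depend only on $G$, $(V_j)$, $H$ and such fixed choices. We write $a_T\asymp b_T$ if $cb_T\le a_T\le Cb_T$ for all large $T$.
\item For a compact interval $J$, the \emph{ramp} $\iota_J$ is the continuous function which is $0$ to the left of $J$, affine on $J$, and $1$ to the right of $J$.
\end{itemize}

\section{Preliminaries from Gaussian analysis, rough paths and Lie theory}\label{sec.pre}

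\subsection{Review of fractional Brownian motion}

We use the representation
\[
w_t=c_H\int_\R\bigl((t-s)_+^{H-1/2}-(-s)_+^{H-1/2}\bigr)\,dW_s
\]
and the filtration $(\mathcal F_t)$ of the increments of the Brownian motion $W$. Let $\mathcal Iu$ be the same integral with $u_s\,ds$ in place of $dW_s$. Then $\mathcal I$ is an isometry from $L^2$ onto the Cameron--Martin space $\cH$, and $\mathcal I^{-1}h$ is a one-sided fractional derivative or integral of $h'$. Moreover,
\begin{equation}\label{fourier}
\|h\|_\cH^2=c\int|\tau|^{2H-1}|\widehat{h'}(\tau)|^2d\tau,\qquad
\operatorname{Var}\int f\,dw^1=c'\int|\tau|^{1-2H}|\hat f(\tau)|^2d\tau .
\end{equation}
In particular $\|\iota_J\|_\cH=c|J|^{-H}$. We also have $|h_t-h_s|\le|t-s|^H\|h\|_\cH$. The facts below will be used; see \cite{bog} where no other reference is given.
\begin{enumerate}
\item[{\bf (G1)}] If $0<R\le T^H$, then $-\log\PP(\sup_{t\le T}|w_t|\le R)$ lies between $cTR^{-1/H}$ and $CTR^{-1/H}$ \cite{mr}.
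\item[{\bf (G2)}] $\PP(w\in A+h)\ge\PP(w\in A)^2\exp(-\|h\|_\cH^2)$ for $h\in\cH$. This follows from the Cameron--Martin formula and the Cauchy--Schwarz inequality.
\item[{\bf (G3)}] Symmetric convex sets are positively correlated under a centered Gaussian measure \cite{roy}. Their probability can only decrease when an independent process is added (Anderson's inequality). If a measurable seminorm satisfies $q\le s\|\cdot\|_\cH$ on $\cH$, then $\PP(q(w)>\E q(w)+a)\le e^{-a^2/2s^2}$.
\item[{\bf (G4)}] Let $X_1,\dots,X_k$ be jointly Gaussian centered processes, with joint covariance $\Gamma$. Let $\Gamma_0$ be its block diagonal part, and let $f_i\ge0$ be bounded. If $\Gamma\le p\Gamma_0$, then $\E\prod f_i(X_i)\le\prod(\E f_i(X_i)^p)^{1/p}$. If $\Gamma\ge p\Gamma_0$ with $p>0$, the reverse inequality holds. This is \cite[Theorem 1]{cdp}, extended from vectors to processes by martingale convergence.
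\item[{\bf (G5)}] Let $h_1,\dots,h_k\in\cH$ satisfy $\|\sum a_ih_i\|^2_\cH\le b\sum a_i^2$ with $b\le1$. Then, on an extended probability space, $w=r+\sum g_ih_i$. Here the $g_i$ are independent standard normal variables, and $r$ is an independent centered Gaussian process with $(1-b)\operatorname{Cov}w\le\operatorname{Cov}r\le\operatorname{Cov}w$.
\end{enumerate}

\begin{lemma}\label{lem.cov}
In the notation of {\rm (G4)}, the following hold.
\begin{enumerate}
\item[{\rm (1)}] The increments of $w$ before and after a given time satisfy $\Gamma\ge c\Gamma_0$.
\item[{\rm (2)}] If $H\le1/2$, the increments of $w$ on the intervals $[k,k+1]$ satisfy $\Gamma\le C\Gamma_0$.
\item[{\rm (3)}] If a linear map $(L_1,L_2)$ from $\fr g$ to a direct sum is onto, then $(L_1w,L_2w)$ satisfies $\Gamma\ge c\Gamma_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{fourier}, (1) is the boundedness of the Hilbert transform on $L^2(|\tau|^{1-2H}d\tau)$, which holds since $|1-2H|<1$.

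Assertion (2) is trivial for $H=1/2$, so let $H<1/2$. If $f_k$ is supported in $[k,k+1]$, Sobolev's inequality gives $\|f_k\|_{L^1}^2\le C\operatorname{Var}\int f_k\,dw^1$. Hence the correlation of $\int f_j\,dw^1$ and $\int f_k\,dw^1$ is $O((1+|j-k|)^{2H-2})$, which is summable.

In (3), $\Gamma$ is the tensor product of the scalar FBM covariance with a positive definite matrix.
\end{proof}

\subsection{Review of rough differential equations on Lie groups}

Fix $\alpha\in((\lfloor1/H\rfloor+1)^{-1},H)$. We identify $w$ with its canonical $\alpha$-H\"older lift. Cameron--Martin paths are added by Young translation, which almost surely commutes with the lift \cite[Chapter 15]{fv}. No lift is needed if $H>1/2$, since then $\alpha>1/2$.

For a geometric rough path $x$, let $y(x)$ solve $dy=y\,dx$, $y_0=\ee$. Put $y_J(x)=y_s^{-1}y_t$ for $J=[s,t]$. Let $\rn{x}_J$ be the homogeneous $\alpha$-H\"older norm of $x|_J$ after $J$ is reparametrized by $[0,1]$. We drop the index when $J=[0,1]$.
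\begin{enumerate}
\item[{\bf (R1)}] The solution is global, and $d(y_J(x))\le C(\rn x_J+\rn x_J^{1/\alpha})$. This is the local estimate of \cite[Chapter 10]{fv} combined with left invariance.
\item[{\bf (R2)}] $\PP(\rn w_J>a)\le C\exp(-ca^2|J|^{-2H})$, and the zero rough path lies in the support of $w$ \cite[Chapter 15]{fv}. The $C^\alpha[0,1]$ norm of $\Ad y_t^{-1}$, which solves a linear equation, has all moments \cite{cll}.
\item[{\bf (R3)}] For Lipschitz paths $\varphi_i$, the map $g\mapsto y_1(x+\sum g_i\varphi_i)$ is smooth, and its derivatives are jointly continuous in $(x,g)$ \cite[Chapter 11]{fv}. The derivative of $y_1$ in the direction $\varphi$ is $(\int_0^1\Ad(y_t)\varphi'_t\,dt)\,y_1$.
\end{enumerate}
Put $\Phi(x,\xi)=y_1(x+\xi\iota_{[0,1]})$, so that $\Phi(0,\xi)=\exp\xi$. By (R3) there is $\kappa\in(0,1)$ such that
\begin{equation}\label{bilip}
\Phi(x,\cdot)\text{ is bi-Lipschitz on }\{|\xi|\le\kappa\},\text{ uniformly in }\rn x\le3\kappa .
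\end{equation}

\subsection{Review of Lie theory}

We refer to \cite{kn}. Let $\fr r$ be the radical of $\fr g$, $\fr n$ the nilradical, and $\fr l=\fr s_c\oplus\fr s$ a Levi factor. Here $\fr s_c$ is compact and $\fr s$ has no compact ideal. Let $S$ be the adjoint group of $\fr s$. We write $\pi$ both for the quotient map $G\to S$ and for its differential. The group $G$ is amenable if and only if $\fr s=0$ \cite{pat}.

Let $\fr s=\fr k\oplus\fr p$ be a Cartan decomposition and $K\subset S$ the corresponding maximal compact subgroup. The Killing form $\cB$ is negative on $\fr k$ and positive on $\fr p$. We say that $G$ has \emph{equal rank} if $\fr k$ contains a Cartan subalgebra of $\fr s$. This holds if and only if $S$ has a discrete series \cite{hc}.

By Lie's theorem, $\ad\fr r$ is triangular on $\fr g_{\mathbb C}$. Take the real parts of its diagonal entries and extend them by $0$ on $\fr l$. Let $\cR$ be the set of nonzero linear forms so obtained. They vanish on $\fr n+[\fr g,\fr g]$. Varopoulos's \emph{condition} (C) says that $0$ lies in the convex hull of $\cR$. It fails when $\cR=\emptyset$.

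Suppose $\fr s\neq0$. Let $\lambda$ be the left regular representation on $L^2(S)$. For a unit vector $f$, put $|z|_f=\|\lambda(z)f-f\|$. This function of $z$ is subadditive.
\begin{enumerate}
\item[{\bf (S1)}] $\sup_{z\in B_1}|z|_f\ge c$ for every unit vector $f$. This is non-amenability \cite{pat}.
\item[{\bf (S2)}] If $f$ is a $K$-invariant unit vector, then $|\langle\lambda(z)f,f\rangle|\le Ce^{-cd(z)}$ \cite{chh}.
\end{enumerate}

\section{The return density and the bridge}\label{sec.den}

Let $F\ge0$ be a functional of the path on $[0,T]$. We call $F$ \emph{admissible with constant $\ell$} if $F(w)\in L^{4n}$ and $|F(x+h)-F(x)|\le\ell\|h\|_\cH$ whenever $F(x)<\infty$. The point of the next proposition is that its constants do not depend on $T$.

\begin{proposition}\label{prop.den}
Let $T\ge1$ and $\theta=1/(2n+1)$.
\begin{enumerate}
\item[{\rm (1)}] If $F$ is admissible, the measure $\E[F(w);y_T\in dx]$ has a continuous density $p^F_T$. If moreover $F\le1$, then
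\[
p_T^F(\ee)\le C(1+\ell)\,\E[F(w);y_T\in U]^\theta .
\]
\item[{\rm (2)}] The number $p_T:=p^1_T(\ee)$ satisfies $p_T\ge c\,\PP(y_T\in U)^C$.
\item[{\rm (3)}] $p_T\ge c\,\PP(y_{T/2}\in U'g)^C$ for every $g\in G$. In particular $p_T>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a smooth probability density $\psi$ with support in $(0,1)$. For $\delta\in(0,1]$ and $\xi\in\fr g$, put
\[
h^\xi_t=\int_0^t\delta^{-1}\psi(s/\delta)\Ad(y_s^{-1})\xi\,ds .
\]
The path $\exp(\xi\int_0^{t/\delta}\psi)\,y_t$ solves the equation driven by $w+h^\xi$. Hence $y_T(w+h^\xi)=\exp(\xi)\,y_T(w)$.

The process $u^\xi=\mathcal I^{-1}h^\xi$ is adapted. Define $Y\in\fr g$ by $\langle Y,\xi\rangle=\int_0^\infty\langle u^\xi,dW\rangle$, and put $\Theta=\sum_j\|h^{V_j}\|_\cH^2$. Since $\alpha>H-1/2$, scaling and \eqref{fourier} give
\begin{equation}\label{theta}
\Theta\le C\delta^{-2H}\,\|\Ad y_{\delta\cdot}^{-1}\|^2_{C^\alpha[0,1]} .
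\end{equation}
Apply Girsanov's theorem to $u^\xi$ stopped when its energy reaches $k$, and let $k\to\infty$. Since $\|h^\xi\|^2_\cH\le|\xi|^2\Theta$, we obtain for $f\ge0$
\begin{equation}\label{girs}
\E\bigl[f(\exp(\xi)y_T)\,F(w+h^\xi)\,e^{-\langle Y,\xi\rangle-|\xi|^2\Theta/2}\bigr]\le\E[f(y_T)F(w)] .
\end{equation}

(1) Take $\delta=1$. By (R2), $\Theta$ and $Y$ have all moments, and they do not depend on $T$. Let $|\xi|=1$ and $0\le f\in C^1_c(G)$. Use \eqref{girs} for $\pm s\xi$, together with
\[
F(w+h^{\pm s\xi})\,e^{\mp s\langle Y,\xi\rangle-s^2\Theta/2}\ge F(w)-sZ-s^2F(w)\Theta/2,\qquad Z:=F(w)|Y|+\ell\sqrt\Theta .
\]
Letting $s\to0$, we get $|\E[(\xi^Rf)(y_T)F(w)]|\le\E[f(y_T)Z]$, where $\xi^R$ is the right-invariant vector field of $\xi$.

These vector fields preserve the left Haar measure. So the first derivatives of $\E[F;y_T\in dx]$ are measures dominated by $\E[Z;y_T\in dx]$. It follows that the density exists and that
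\[
|\xi^Rp^F_T(x)|\le p^1_T(x)\,\E[Z\mid y_T=x] .
\]
Put $q=2n$. For $F=1$, this gives $\|\xi^R(p^1_T)^{1/q}\|_{L^q}\le\|Y\|_{L^q}$. By Sobolev's embedding, $p_T^1$ is bounded on each compact set, uniformly in $T$. For general $F$, the local $W^{1,q}$ norm of $p^F_T$ is therefore at most $C(\|F\|_{L^q}+\|Z\|_{L^q})$. By Morrey's inequality, $p^F_T$ is locally $1/2$-H\"older continuous.

If $F\le1$, put $P=\E[F;y_T\in U]$. Averaging over a ball $B_\rho\subset U$ gives $p^F_T(\ee)\le C(1+\ell)\rho^{1/2}+C\rho^{-n}P$. Choose $\rho=cP^{2\theta}$.

(2) Put $P=\PP(y_T\in U)$, which we may assume positive. Choose $\delta$ with $\delta^{-2H}=C_1\log(2/P)$, where $C_1$ is large. By (R2) and \eqref{theta}, we have $\Theta\le C\delta^{-2H}$ outside an event of probability $P/4$. By the exponential martingale inequality, we also have $|Y|\le C\delta^{-2H}$ outside a further event of probability $P/4$. So, with probability at least $P/2$, we have $y_T\in U$ and the exponential in \eqref{girs} is at least $cP^C$ for all $|\xi|\le1$.

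Take $F=1$ and $f=|B_\ve|^{-1}1_{B_\ve}$, and integrate \eqref{girs} over $|\xi|<2r_0$. On $\{y_T\in U\}$ we have $\int f(\exp(\xi)y_T)\,d\xi\ge c$ for small $\ve$. Letting $\ve\to0$ proves (2).

(3) Let $\hat y$ be the solution driven by the FBM $s\mapsto w_{T-s}-w_T$. Then $y_T=y_{T/2}\,\hat y_{T/2}^{-1}$. If both $y_{T/2}$ and $\hat y_{T/2}$ lie in $U'g$, then $y_T\in U$. These two events have the same probability, and they depend on the increments before and after $T/2$ respectively. Now use (G4), Lemma \ref{lem.cov} (1), and (2).
\end{proof}

Apply (1) to $F=\|w\|_{C^\alpha[0,T]}$. It shows that the laws $\PP(w\in\cdot\mid y_T\in B_\ve)$ are tight on $C([0,T],\fr g)$ as $\ve\to0$. They converge to the probability measure $\mu_T$ determined by
\begin{equation}\label{bridge}
\int F\,d\mu_T=p^F_T(\ee)/p_T\qquad\text{for bounded Lipschitz }F\ge0 .
\end{equation}
This is the law of the driving path of the fractional diffusion bridge from $\ee$ to $\ee$. It is the counterpart on $G$ of the measure $\mu^H_{a,a}$ of \cite{ina}.

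\section{Large time behavior of the density and of the bridge}\label{sec.main}

For $H>1/2$ we put
\[
\sigma=\frac{2H-1}{2H+1},\qquad\gamma=1-(2H-1)\sigma=2\sigma+2-2H=\frac{2H(3-2H)}{2H+1}.
\]

\begin{theorem}\label{thm.main}
Let $G$ be a connected Lie group, $(V_j)$ a basis of $\fr g$, and $H\in(1/4,1)$. As $T\to\infty$, the following hold.
\begin{enumerate}
\item[{\rm (1)}] If $G$ is amenable and {\rm (C)} fails, then $T^{-C}\le p_T\le C$.
\item[{\rm (2)}] If $G$ is amenable and {\rm (C)} holds, then $-\log p_T\asymp T^{H/(1+H)}$.
\item[{\rm (3)}] If $G$ is non-amenable and $H\le1/2$, then $-\log p_T\asymp T$.
\item[{\rm (4)}] If $G$ is non-amenable of equal rank and $H>1/2$, then $-\log p_T\asymp T^\gamma$.
\item[{\rm (5)}] If $G$ is non-amenable of unequal rank and $H>1/2$, then
\[
-T^{-\gamma}\log p_T\to\infty\qquad\text{and}\qquad-\log p_T\le CT/(\log T)^{1/H}.
\]
\end{enumerate}
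\end{theorem}

Assertions (1)--(3) are proved in Section \ref{sec.proof}, and (4)--(5) in Section \ref{sec.young}. Nilpotent groups and the affine group of the line fall under (1), and the group Sol under (2). The groups $SL(2,\R)$ and $SU(p,q)$ have equal rank. The groups $SL(2,\mathbb C)$ and $SL(k,\R)$, $k\ge3$, do not. Since $H/(1+H)<1/2<\gamma<1$, we obtain the following form of Kesten's theorem.

\begin{corollary}
If $H\le1/2$, then $G$ is amenable if and only if $T^{-1}\log p_T\to0$. If $H>1/2$, then $T^{-1}\log p_T\to0$ for every $G$. For every $H\in(1/4,1)$, $G$ is amenable if and only if $\log p_T=O(\sqrt T)$.
\end{corollary}

Next we describe the bridge. Put
\[
\Psi_T=\max_{\chi\in\cR}\,\max_{t\le T}\chi(w_t),\qquad
\Sigma_T=\frac1{\lfloor T\rfloor}\sum_{0\le k<\lfloor T\rfloor}|w_{k+1}-w_k| .
\]
Without conditioning, $\Psi_T$ has order $T^H$, and the mean speed $\Sigma_T$ converges to $\E|w_1|$.

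\begin{theorem}\label{thm.bridge}
The following hold with $\mu_T$-probability tending to $1$.
\begin{enumerate}
\item[{\rm (1)}] If $G$ is amenable and {\rm (C)} holds, then $cT^{H/(1+H)}\le\Psi_T\le CT^{H/(1+H)}$.
\item[{\rm (2)}] If $G$ is non-amenable and $H>1/2$, then $\Sigma_T\ge c(\log T)^{1/(H(2H-1))}$. If moreover $G$ has equal rank, then $cT^\sigma\le\Sigma_T\le CT^\sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be $\pm\Psi_T$ or $\pm\Sigma_T$. Apply \eqref{bridge} and Proposition \ref{prop.den} (1) to $F=\min(1,(X-a+1)_+)$, which is admissible with constant $CT^H$. This gives
\[
\mu_T(X\ge a)\le CT^Hp_T^{-1}\,\PP(y_T\in U,\ X\ge a-1)^\theta .
\]
For (1), insert \eqref{psi.low} and Lemma \ref{lem.root} below. For (2), insert \eqref{speed.up} and Proposition \ref{prop.gap}. If $c$ is small and $C$ is large, these bounds beat the lower bounds for $p_T$ in Theorem \ref{thm.main} by an arbitrarily large factor in the exponent.
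\end{proof}

\begin{remark}
Two quantities are left undetermined: the polynomial exponent in Theorem \ref{thm.main} (1), and the exact order in (5). We do not know whether $T/(\log T)^{1/H}$ is the true order in (5).
\end{remark}

\begin{remark}
We comment on earlier work. For $H=1/2$, Theorem \ref{thm.main} is known in sharper forms \cite{var1,var2}. Kesten's criterion has been extended to dependent increments coming from Gibbs--Markov maps and hyperbolic systems \cite{sta,ds}. There the memory decays exponentially. For $H\ne1/2$, density estimates were obtained in small time \cite{got}, and on free nilpotent groups, where exact scaling is available \cite{bfo}. The ergodic theory started in \cite{hai} concerns dissipative equations. We know of no earlier classification of the large time decay for FBM on Lie groups.

Several ideas in the proofs are borrowed. Confining the roots and counting volume is Varopoulos's strategy. Girsanov shifts on Lie groups appear in \cite{bc}. The Sobolev argument in Proposition \ref{prop.den} is in the spirit of \cite{baca}. Averaging in a rotating frame is classical, and the corrector in Section \ref{sec.young} is Gordin's \cite{gor}.
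\end{remark}

\section{Proof of Theorem \ref{thm.main} (1)--(3)}\label{sec.proof}

\subsection{Lower bounds}

All our lower bounds come from confining the path. Define the event
\[
\mathcal A(T,R)=\{\chi(w_t)\le R\text{ and }d(\pi y_t)\le R\text{ for all }\chi\in\cR,\ t\le T\}.
\]

\begin{proposition}\label{prop.conf}
If $T$ is large, $\log T\le R\le T^{3/2}$ and $\PP(\mathcal A(T,R))\ge e^{-R}$, then $p_T\ge e^{-CR}$.
\end{proposition}
\begin{proof}
Let $\fr r_0$ be the centralizer of $\fr l$ in $\fr r$, and let $\fr q$ be a Cartan subalgebra of $\fr r_0$. Then $\fr q$ is nilpotent and commutes with $\fr l$. Since $\fr r=\fr r_0+[\fr l,\fr r]$ and $\fr r_0=\fr q+[\fr r_0,\fr r_0]$, we have $\fr r=\fr n+\fr q$.

Let $N,Q,L$ be the simply connected groups of $\fr n,\fr q,\fr l$. Then $G$ is a quotient of $\hat G=N\rtimes(Q\times L)$. Each $\chi\in\cR$, and also $\pi$, defines a homomorphism on $\hat G$. Fix a compact neighborhood $D$ of the identity in $\hat G$. Consider chains $x_0=\ee,x_1,\dots,x_m$ such that, for all $k$ and all $\chi\in\cR$,
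\[
x_{k-1}^{-1}x_k\in D,\qquad\chi(x_k)\le R,\qquad d(\pi x_k)\le R .
\]
Let $E(m,R)$ be the set of their endpoints. We claim that, for $m\ge2$ and $R\ge1$,
\begin{equation}\label{vol}
\text{the right Haar measure of }E(m,R)\text{ is at most }(me^R)^C .
\end{equation}

Write $x_k=n_kq_kl_k$. In these coordinates the right Haar measure is the product of the Haar measures of $N$, $Q$ and $L$. We treat the three factors in turn.

By nilpotency, $q_k=\exp\xi_k$ with $|\xi_k|\le m^C$. The eigenvalues of $\ad\xi_k$ have real parts at most $R$. Putting this matrix in unitarily triangular form, we get $\|\Ad q_k\|\le m^Ce^R$ on $\fr n$.

Next, $l_k=l'_kz_k$, where $d(l_k')\le CR$ and $z_k$ lies in the center $\mathcal Z$ of the universal cover $\tilde S\subset L$ of $S$. The image of $\mathcal Z$ in a finite-dimensional representation is finite. So $\|\Ad l_k\|\le e^{CR}$ on $\fr n$.

By the Iwasawa decomposition, $S$ acts on the compact manifold $K$, and $\tilde S$ acts on its universal cover. Bounded elements have uniformly bounded displacement, and $\mathcal Z$ acts as the deck group. Hence the word length of $z\in\mathcal Z$ is at most $C(1+d(z))$. Since $\mathcal Z$ is finitely generated abelian and $d(z_m)\le C(m+R)$, there are at most $(m+R)^C$ possible values of $z_m$. So $l_m$ ranges over a set of measure at most $(me^R)^C$.

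Finally, $n_m$ is a product of $m$ bounded elements of $N$, conjugated by the $q_kl_k$. The Baker--Campbell--Hausdorff formula gives $|\log n_m|\le(me^R)^C$. This proves \eqref{vol}.

Let $D'\subset D$ be a small open neighborhood of the identity such that $D'^{-1}D'$ projects into $U'$. Take a maximal disjoint family of sets $D'x$ with $x\in E(m,R)$. They all lie in $E(m+1,R+C)$. So \eqref{vol} shows that the image of $E(m,R)$ in $G$ is covered by $(me^R)^C$ sets $U'g$.

Lift $w$ to the Lie algebra of $\hat G$ by a linear section. The resulting solution $\hat y$ projects to $y$. Cut $[0,T/2]$ into $m=\lceil T^5\rceil$ equal intervals. By (R1) and (R2), all increments of $\hat y$ over these intervals lie in $D$, except with probability $Ce^{-cT^2}\le e^{-R}/2$. So $\hat y_{T/2}\in E(m,R)$ with probability at least $e^{-R}/2$. Therefore $\PP(y_{T/2}\in U'g)\ge e^{-CR}$ for some $g$, and Proposition \ref{prop.den} (3) applies.
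\end{proof}

We deduce the lower bounds for $p_T$ in (1)--(3).

In case (1), there is $\xi_0\in\fr g$ with $\chi(\xi_0)\le-1$ for all $\chi\in\cR$. The events $\{\sup_{t\le2^j}|w_t|\le2^{(j-1)H}\}$, $j\ge0$, all have the same positive probability. By (G3), the set $A=\{|w_t|\le1+t^H\text{ for all }t\le T\}$ has probability at least $T^{-C}$. Put
\[
h=C_1\,\mathcal I\bigl(s^{-1/2}1_{[1,T]}(s)\bigr)\,\xi_0 .
\]
Then $\|h\|^2_\cH\le C\log T$. Also $\chi(h_t)\le0$ on $[0,T]$, and $\chi(h_t)\le-cC_1t^H$ on $[2,T]$. If $C_1$ is large, $\chi(w_t)\le C$ for $w\in A+h$ and $t\le T$. By (G2), Proposition \ref{prop.conf} applies with $R=C\log T$. The upper bound $p_T\le C$ is contained in Proposition \ref{prop.den} (1).

In case (2), (G1) shows that Proposition \ref{prop.conf} applies with $R=CT^{H/(1+H)}$.

In case (3), (R1), (R2) and Markov's inequality give $\PP(\mathcal A(T,CT))\ge1/2$.

\subsection{Upper bound under condition (C)}

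\begin{lemma}\label{lem.root}
For $T\ge2$ and $R\ge1$, we have $\PP(y_T\in U,\ \Psi_T\ge R)\le CT^Ce^{-R}+Ce^{-cT^2}$.
\end{lemma}
\begin{proof}
Cut $[0,T]$ into $\lceil T^5\rceil$ intervals of equal length $\delta$. For each such interval $J=[t,t+\delta]$, (G5) gives $w=r+\xi\iota_J$. Here $\xi$ is a Gaussian vector in $\fr g$ with covariance $c\delta^{2H}I$, independent of $r$.

By (R2), we may discard an event of probability $Ce^{-cT^2}$ and assume the following for every $J$: $|\xi|\le\kappa$, $\rn r_J\le3\kappa$, and each $\chi(w)$ oscillates by at most $1$ on $J$. If $\Psi_T\ge R$, then $\chi(w_t)\ge R-1$ for some $\chi\in\cR$ and some $J$.

Fix $\chi$ and $J$, and condition on $r$. Then $w_t$, $y_t$ and $y'=y_{[t+\delta,T]}$ are fixed. The element $y_J$ lies in a fixed compact set $D$. By \eqref{bilip}, it has density at most $C\delta^{-nH}$ on the event $|\xi|\le\kappa$. So it suffices to prove
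\[
|D_1|\le Ce^{-R},\qquad D_1:=\{x\in D: y_txy'\in U\}.
\]

Let $\fr z$ be the center of $\fr g$. The radical acts trivially on $\fr g/\fr n$ and on $\fr z$. So $(\fr n/\fr z)_{\mathbb C}$ has an irreducible subquotient on which $\fr r$ acts by scalars with real part $\chi$. Since $\fr l$ acts there with trace zero, the determinant shows that $\Ad y_t$ has an eigenvalue of modulus at least $e^{\chi(w_t)}$ on $\fr n/\fr z$. Hence there is a unit vector $\eta\in\fr n$ such that the nilpotent matrix $X=\ad(\Ad(y_t)\eta)$ satisfies $\|X\|\ge ce^R$.

If both $x$ and $\exp(s\eta)x$ lie in $D_1$, then $e^{sX}\in\Ad(UU^{-1})$, which is bounded. The logarithm is a polynomial on unipotent matrices, so $|s|\le Ce^{-R}$. Thus $D_1$ has at least $ce^R$ disjoint left translates inside a fixed compact set. The claim follows.
\end{proof}

Under (C), a combination of some elements of $\cR$ with positive coefficients vanishes. If $\chi_0$ is one of them, then $\max_{t\le T}|\chi_0(w_t)|\le C\Psi_T$. By (G1),
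\begin{equation}\label{psi.low}
\PP(\Psi_T\le R)\le\exp(-cTR^{-1/H}),\qquad 1\le R\le cT^H .
\end{equation}
Take $R=T^{H/(1+H)}$ here and in Lemma \ref{lem.root}. We get $\PP(y_T\in U)\le Ce^{-cR}$. Proposition \ref{prop.den} (1) completes the proof of (2).

\subsection{Upper bound for non-amenable groups}\label{sub.nonam}

The path $\pi y$ solves \eqref{rde} on $S$, driven by $\pi w$. So, in upper bounds for $\PP(y_T\in U)$, we may assume that $G=S$ and that $U$ is any relatively compact set. Note that $\langle\lambda(x)1_{B_1},1_{UB_1}\rangle\ge|B_1|1_U(x)$. Suppose that, conditionally on a process $r$, the increments $y_J$ over a partition of $[0,T]$ are independent. Then
\begin{equation}\label{product}
\PP(y_T\in U\mid r)\le C\prod_J\bigl\|\E[\lambda(y_J)\mid r]\bigr\| .
\end{equation}

\begin{lemma}\label{lem.stein}
Let $x$ be a random element of $S$. Suppose that its law dominates $a$ times the normalized Haar measure of $x_0B_{2\rho}$, where $\rho\le1$. If $\|f\|=1$ and $\E\|\lambda(x)f-f'\|^2\le\eta$ for some $f'$, then
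\[
|z|_f\le C\sqrt{\eta/a}\,\bigl(1+d(z)/\rho\bigr),\qquad z\in S .
\]
In particular $\eta\ge ca\rho^2$, and $\|\E\lambda(x)\|\le1-ca\rho^2$.
\end{lemma}
\begin{proof}
For $z\in B_\rho$ and $u\in x_0B_\rho$, we have $uz\in x_0B_{2\rho}$ and
\[
|z|_f\le\|\lambda(uz)f-f'\|+\|\lambda(u)f-f'\| .
\]
Averaging over $u$ and using unimodularity, we get $|z|_f\le C\sqrt{\eta/a}$. Subadditivity gives the bound for all $z$, and (S1) gives $\eta\ge ca\rho^2$. For the last assertion, take $f'=\E\lambda(x)f$, for which $\E\|\lambda(x)f-f'\|^2=1-\|f'\|^2$.
\end{proof}

Let $H\le1/2$. By a \emph{loop} we mean a Lipschitz path in $\fr s$ which vanishes outside $(0,1)$. Let $\varphi_0$ be a loop which goes from $0$ to $V_j$ and straight back, for each $j$ in turn.

The derivatives of $y_1$ at $\varphi_0$ in the directions of loops span the tangent space. Indeed, suppose that a linear form $\ell$ annihilates them all. By (R3), $\ell\circ\Ad y_t(\varphi_0)$ is constant in $t$. Hence $\ell\circ\ad V_j=0$ for every $j$, and $\ell=0$ because $\fr s=[\fr s,\fr s]$.

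Choose loops $\varphi_1,\dots,\varphi_n$ whose derivatives form a basis. Since $2H+1\le2$, \eqref{fourier} bounds the $\cH$ norm by the $H^1(\R)$ norm. So (G5) applies with $b=1/2$ to small multiples of the integer translates of our loops:
\[
w=r+\ve\sum_{0\le k<\lfloor T\rfloor}\ \sum_{i=0}^ng_{ik}\,\varphi_i(\cdot-k),
\]
where $\ve>0$ does not depend on $T$. Let $r^{(k)}$ denote the increments of $r$ on $[k,k+1]$.

By (R3), the inverse function theorem and Lemma \ref{lem.stein}, there is a neighborhood $\mathcal O$ of the zero rough path such that
\[
\bigl\|\E[\lambda(y_{[k,k+1]})\mid r]\bigr\|\le1-c\,1_{\mathcal O}(r^{(k)}).
\]
The $r^{(k)}$ have a common law. Its covariance is comparable to that of $w|_{[0,1]}$ and differs from it by finite rank, so the two laws are equivalent. Hence $\PP(r^{(k)}\in\mathcal O)\ge c$ by (R2).

Since $\frac12\operatorname{Cov}w\le\operatorname{Cov}r\le\operatorname{Cov}w$, Lemma \ref{lem.cov} (2) holds for $r$ as well. Now \eqref{product} and (G4) give $\PP(y_T\in U)\le Ce^{-cT}$. Proposition \ref{prop.den} (1) completes the proof of (3).

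\section{The Young case: $H>1/2$}\label{sec.young}

In this section $G$ is non-amenable and $1/2<\alpha<H<1$. We prove Theorem \ref{thm.main} (4) and (5).

\subsection{Lower bounds}

\begin{proposition}\label{prop.spin}
Let $R=CT/(\log T)^{1/H}$. In the equal rank case, let $R=CT^\gamma$ instead. Then $\PP(\sup_{t\le T}d(\pi y_t)\le R)\ge e^{-R}$ for large $T$.
\end{proposition}

This implies the lower bounds for $p_T$ in (4) and (5). Indeed, $\fr g$ maps onto $(\fr g/[\fr g,\fr g])\oplus\fr s$, and the roots factor through the first summand. By (G1), the condition on the roots in $\mathcal A(T,R)$ has probability at least $\exp(-CT^{H/(1+H)})\ge e^{-R}$. By (G4) and Lemma \ref{lem.cov} (3), $\PP(\mathcal A(T,R))\ge e^{-CR}$. So Proposition \ref{prop.conf} applies after $R$ is multiplied by a constant.

\begin{proof}
We may assume $G=S$. Let $\fr t$ be a maximal abelian subalgebra of $\fr k$. Its centralizer $\fr h$ is a Cartan subalgebra of $\fr s$ \cite[Proposition 6.60]{kn}, and $\fr h=\fr t$ in the equal rank case. Choose $Z\in\fr t$ with centralizer $\fr h$. Write $w=w^{\fr h}+w^\perp$ according to $\fr s=\fr h\oplus[Z,\fr s]$.

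Put $v=T^\sigma$ and $h=vTZ\iota_{[0,T]}$, so that $\|h\|_\cH^2\le CT^\gamma$. By (G2), it suffices to prove the estimate for $y(w+h)$. On $[0,T]$ we have
\[
y_t(w+h)=z_t\exp(vtZ+w^{\fr h}_t),\qquad dz=z\,dM,
\]
where
\[
M_t=\int_0^te^{\ad w^{\fr h}_s}\,dX_s,\qquad X_t=\int_0^te^{vs\ad Z}\,dw^\perp_s .
\]
Note that $\exp\fr t$ lies in the compact group $K$.

\medskip\noindent\emph{General case.}
In an eigenbasis of $\ad Z$, the coordinates of $X$ have the form $\int e^{i\omega s}\,db(w_s)$, where $b$ is a complex linear form and $|\omega|\asymp v$. The Fourier transform of $e^{i\omega\cdot}1_{[s,t]}$ is bounded by $\min(|t-s|,2/|\tau-\omega|)$. So \eqref{fourier} gives, for fixed $\beta\in(\alpha,H)$,
\[
\E|X_t-X_s|^2\le C\min\bigl(|t-s|^{2H},\,|t-s|v^{1-2H}\bigr)\le C|t-s|^{2\beta}v^{-2(H-\beta)} .
\]
Put $\eta_0=\sigma(H-\beta)/2$. By Kolmogorov's criterion and Gaussian tails, the following event has probability tending to $1$:
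\[
\rn X_{[k,k+1]}\le T^{-\eta_0}\quad\text{and}\quad\rn w_{[k,k+1]}\le\log T\qquad\text{for all integers }0\le k\le T .
\]
This event is symmetric and convex in $w$. So is the event $\{\sup_{t\le T+1}|w^{\fr h}_t|\le\eta\log T\}$, where $\eta>0$ is a small constant. By (G1) and (G3), their intersection has probability at least $\exp(-CT/(\log T)^{1/H})$.

On this intersection, Young's estimate gives
\[
\rn M_{[k,k+1]}\le CT^{C\eta-\eta_0}\log T\le T^{-\eta_0/2}.
\]
By (R1), $d(y_t(w+h))\le CT^{1-\eta_0/2}+C\log T$ for all $t\le T$. This suffices.

\medskip\noindent\emph{Equal rank.}
Now $d(y_t(w+h))\le d(z_t)+C$. By Markov's inequality it suffices to prove
\begin{equation}\label{slow}
\E\sup_{t\le T}d(z_t)\le CTv^{1-2H}=CT^\gamma .
\end{equation}
We first show that the corrector $\Gamma_t=\E[M_T-M_t\mid\mathcal F_t]$ satisfies
\begin{equation}\label{corr}
\|\Gamma_t\|_{L^2}\le Cv^{-H},\qquad t\le T .
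\end{equation}

In a basis of root vectors, each coordinate of $M$ has the form $\int e^{i\omega s+i\vartheta(w_s)}\,db(w_s)$. Here $\vartheta\ne0$ is a real linear form and $|\omega|\asymp v$. Write $b=k_0\vartheta+b^\perp$ with $k_0\in\mathbb C$ and $b^\perp$ orthogonal to $\vartheta$. Then $b^\perp(W)$ and $\vartheta(W)$ are independent.

Put $m_s=\E[w_{t+s}-w_t\mid\mathcal F_t]$. By the moving average representation, $m$ is smooth on $(0,\infty)$, with $\|m'_s\|_{L^4}\le Cs^{H-1}$ and $\|m''_s\|_{L^4}\le Cs^{H-2}$. Moreover, for some $a>0$,
\[
\E[e^{i\vartheta(w_{t+s}-w_t)}\mid\mathcal F_t]=e^{i\vartheta(m_s)-as^{2H}}.
\]
For the term in $d\vartheta$ we use $e^{i\vartheta}d\vartheta=-i\,d(e^{i\vartheta})$, and for the term in $db^\perp$ we use independence. Up to a factor of modulus one, the coordinate of $\Gamma_t$ is then
\[
\int_0^{T-t}e^{i\omega s}\phi(s)\,ds,\qquad\phi(s)=e^{i\vartheta(m_s)-as^{2H}}\bigl(b(m_s')+2iHak_0s^{2H-1}\bigr).
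\]
We have $\|\phi(s)\|_{L^2}\le Cs^{H-1}$ and $\|\phi'(s)\|_{L^2}\le Cs^{H-2}$. Estimate the integral directly on $s\le1/v$, and integrate by parts on $s\ge1/v$. Both parts are $O(v^{-H})$ in $L^2$. This proves \eqref{corr}.

Cut $[0,T]$ into $\lceil Tv\rceil$ intervals $J_k=[t_k,t_{k+1}]$ of equal length $\delta\asymp1/v$. Since $\exp\fr t\subset K$ and $v\delta\le1$, Young's estimate gives $\rn M_{J_k}\le C(1+\rn w_{J_k})\rn w_{J_k}$. Hence $\rn M_{J_k}$ is $O(\delta^H)$ in every $L^q$. By (R1), so is the rescaled H\"older norm of $z$ on $J_k$.

Let $\tilde d(x)=\int d(xu)\psi(u)\,du$, where $\psi$ is a smooth compactly supported probability density. Then $\tilde d-d$ is bounded, and so are the first and second left-invariant derivatives of $\tilde d$. Write $\nabla_k=\nabla\tilde d(z_{t_k})$. Young's estimate gives
\[
\tilde d(z_{t_{k+1}})-\tilde d(z_{t_k})=\nabla_k\cdot(M_{t_{k+1}}-M_{t_k})+O_{L^1}(\delta^{2H}).
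\]
The variables $D_k=M_{t_{k+1}}-M_{t_k}+\Gamma_{t_{k+1}}-\Gamma_{t_k}$ are martingale differences with $\|D_k\|_{L^2}\le C\delta^H$. Summation by parts gives
\[
\sum_{k<j}\nabla_k\cdot(M_{t_{k+1}}-M_{t_k})=\sum_{k<j}\nabla_k\cdot D_k+\sum_{k<j}(\nabla_{k+1}-\nabla_k)\cdot\Gamma_{t_{k+1}}+\nabla_0\cdot\Gamma_0-\nabla_j\cdot\Gamma_{t_j}.
\]
Each term of the second sum is $O_{L^1}(\delta^{2H})$. By Doob's inequality, the maximum over $j$ of the first sum is $O_{L^2}((T\delta^{2H-1})^{1/2})$. The same bound holds for $\max_j|\Gamma_{t_j}|$ and for the largest oscillation of $z$ on an interval $J_k$, since a maximum is bounded by the root of the sum of squares. This proves \eqref{slow}.
\end{proof}

\subsection{An algebraic lemma}

In the upper bound, the rank condition enters only through the next lemma. For $u\in\fr s$, let $D_u=\int_0^1e^{-t\ad u}\,dt$ be the left-trivialized differential of $\exp$ at $u$.

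\begin{lemma}\label{lem.index}
Assume unequal rank. For every $u\in\fr s$ there is $\zeta\in\fr p$ with $\cB(\zeta,\zeta)=1$ and $\cB(D_u\zeta,D_u\zeta)\ge1$.
\end{lemma}
\begin{proof}
The set of $u$ with this property is closed. So we may assume that $u$ is regular semisimple. Its centralizer $\fr h$ is then a Cartan subalgebra. Consider the quadratic form
\[
q(\xi)=\cB(D_u\xi,D_u\xi)-\cB(\xi,\xi)=\cB\bigl(\xi,(\phi(\ad u)-1)\xi\bigr),\qquad\phi(z)=\Bigl(\frac{\sinh(z/2)}{z/2}\Bigr)^2 .
\]
It suffices to find a subspace of dimension larger than $\dim\fr k$ on which $q\ge0$. Such a subspace meets $\fr p$ nontrivially.

For a root $a$ of $\fr h_{\mathbb C}$, let $E_a$ be the real part of the sum of the root spaces of the distinct roots among $\pm a,\pm\bar a$. Then $\fr s$ is the direct sum of $\fr h$ and the distinct $E_a$. This sum is orthogonal for both $\cB$ and $q$. Let $\nu(E)$ be the negative index of $\cB$ on $E$. These indices add up to $\dim\fr k$. We show that each $E_a$ has a subspace of dimension $\nu(E_a)$ on which $q\ge0$.
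\begin{itemize}
\item Let $\bar a=-a$. Then $\cB$ is definite on $E_a$, and $q=(\phi(a(u))-1)\cB$ there. Since $a(u)$ is imaginary, $0\le\phi(a(u))\le1$. If $\cB$ is negative on $E_a$, then $q\ge0$ on all of $E_a$. Otherwise $\nu(E_a)=0$.
\item Let $\bar a\ne-a$. The real part of the sum of the root spaces of $a$ and $\bar a$ has half the dimension of $E_a$. It is $\cB$-isotropic, so its dimension is $\nu(E_a)$. It is also $\ad u$-invariant, so $q$ vanishes on it.
\end{itemize}
Finally, $q=0$ on $\fr h$. In unequal rank, $\cB$ is not negative definite on any Cartan subalgebra, so $\dim\fr h>\nu(\fr h)$. The sum of $\fr h$ and the subspaces found above has the required dimension.
\end{proof}

\subsection{Upper bounds}

The covariances of the unit increments of $w^1$ in $[0,\lfloor T\rfloor]$ are positive, and they add up to $\lfloor T\rfloor^{2H}$. So the seminorm $\Sigma_T$ satisfies $\Sigma_T\le\lfloor T\rfloor^{H-1}\|\cdot\|_\cH$ on $\cH$. By (G3),
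\begin{equation}\label{speed.up}
\PP(\Sigma_T>v)\le\exp(-cv^2T^{2-2H}),\qquad v\ge C .
\end{equation}
The next proposition says that it is costly to return at a low speed.

\begin{proposition}\label{prop.gap}
Let $m=1$. In the unequal rank case, $m$ may be any positive integer. There is $v_0(m)$ such that, for $v\ge v_0(m)$ and $T\ge2$,
\[
\PP(y_T\in U,\ \Sigma_T\le v)\le C\exp\Bigl(-\frac{c\,m^{2H-1}}{(\log2m)^2}\,v^{1-2H}T\Bigr)+Ce^{-cT}.
\]
The constants $c$ and $C$ do not depend on $m$.
\end{proposition}

The upper bounds for $p_T$ follow at once. Take $v=aT^\sigma$ with a fixed $a\ge1$. Combining \eqref{speed.up}, Proposition \ref{prop.gap} and Proposition \ref{prop.den} (1), we get
\[
\liminf_{T\to\infty}\frac{-\log p_T}{T^\gamma}\ge c\min\Bigl(a^2,\ \frac{m^{2H-1}}{(\log2m)^2}\,a^{1-2H}\Bigr).
\]
For (4), take $a=m=1$. For (5), let $m\to\infty$ and then $a\to\infty$. So the proof below completes the proofs of Theorems \ref{thm.main} and \ref{thm.bridge}.

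\begin{proof}
Since $|\pi\xi|\le|\xi|$, we may assume $G=S$, as in Subsection \ref{sub.nonam}.

\medskip\noindent\emph{Step 1: splitting the noise.}
Let $v\ge m$. Choose $\delta$ such that $1/\delta$ is a multiple of $m$ in $[8v/\kappa,9v/\kappa]$. Cut $[0,\lfloor T\rfloor]$ into intervals $J$ of length $m\delta$. Let $J'$ be the last subinterval of $J$ of length $\delta$.

The function $\sum_{j\in\mathbb Z}|\tau+2\pi j|^{2H-1}\min(1,|\tau+2\pi j|^{-2})$ is bounded, because $0<2H-1<1$. By \eqref{fourier}, it follows that
\[
\Bigl\|\sum_ka_k\iota_{[k,k+1]}\Bigr\|_\cH^2\le C\sum_ka_k^2 .
\]
By scaling and (G5), we can therefore write
\[
w=r+\sum_J\bigl(\ve g_J\iota_J+\ve'g'_J\iota_{J'}\bigr),\qquad\ve=c_0(m\delta)^H,\quad\ve'=c_0\delta^H .
\]
Here $g_J,g_J'$ are independent standard Gaussian vectors in $\fr s$, independent of $r$. The constant $c_0$ does not depend on $m$, $v$ or $T$. Given $r$, the $y_J$ are independent.

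\medskip\noindent\emph{Step 2: most unit intervals are good.}
Let $R_k(x)$ be the $\alpha$-H\"older seminorm on $[k,k+1]$ of the path $x$ minus its chord. Call $k$ \emph{good} if $|r_{k+1}-r_k|\le8v$ and $R_k(r)\le K_0$, where $K_0$ is a large constant.

For $h\in\cH$, \eqref{fourier} gives $\|h\|^2_\cH=c\iint|h'_t-h'_s|^2|t-s|^{-2H}ds\,dt$. The Sobolev--Poincar\'e inequality on each unit interval bounds the $L^{1/(1-H)}$ norm of $h'$ minus its mean. Hence $\sum_kR_k(h)^2\le C\|h\|^2_\cH$. By (G3), applied to $w$ and then transferred to $r$ by Anderson's inequality,
\[
\sum_{k<\lfloor T\rfloor}R_k(r)^2\le K_0^2\lfloor T\rfloor/4
\]
except with probability $e^{-cT}$.

The unit increments of $w-r$ are independent Gaussian vectors with bounded variance. So, for large $v$, $\Sigma_T(w-r)\le v$ except with probability $e^{-cT}$. Outside these two exceptional events, $\Sigma_T(w)\le v$ implies that at least half of the $k$ are good.

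In view of \eqref{product}, it remains to prove the following. If $J$ lies in a good unit interval and $v\ge v_0(m)$, then $A=\E[\lambda(y_J)\mid r]$ satisfies
\begin{equation}\label{gap}
1-\|A\|^2\ge c\,\ve^2/(\log2m)^2 .
\end{equation}
Indeed, a unit interval contains $1/(m\delta)$ intervals $J$, and $\ve^2/(m\delta)\asymp(m/v)^{2H-1}$.

\medskip\noindent\emph{Step 3: the basic gap.}
Fix $r$, and write $y_J=x(g,g')$ with $g=g_J$ and $g'=g'_J$. Reparametrized by $[0,1]$, the increments of $r$ on $J$ are $tu$ plus an error. Here $|u|\le\kappa m$, and the error has H\"older norm at most $K_0(m\delta)^\alpha$.

Let $f$ be a unit vector, and put
\[
\eta=1-\|Af\|^2=\E\|\lambda(x(g,g'))f-Af\|^2 .
\]
There is a value of $g$ with $|g|\le1$ for which the expectation over $g'$ is at most $C\eta$. For this $g$ we have $x(g,g')=x_1\Phi(x',\ve'g')$, where $x_1$ and $x'$ do not depend on $g'$. For large $v$ we have $\rn{x'}\le3\kappa$. By \eqref{bilip}, Lemma \ref{lem.stein} applies with $a\ge c$ and $\rho=c\ve'$. Hence
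\begin{equation}\label{smooth}
|z|_f\le C\sqrt\eta\,\bigl(1+d(z)/\ve'\bigr)\quad\text{for all }z\in S,\qquad\text{and}\qquad\eta\ge c\,\ve'^2 .
\end{equation}
This proves \eqref{gap} for $m=1$.

\medskip\noindent\emph{Step 4: the gap in unequal rank.}
We may assume $\eta\le\ve^2$. Then \eqref{smooth} gives $|z|_f\le C\ve+Cm^Hd(z)$. So $|z|_f\le1/8$ on $B_\rho$, where $\rho=cm^{-H}$ and $v$ is large.

Let $f_1$ be the average of $\lambda(z)f$ over $z\in B_\rho$, so that $\|f_1-f\|\le1/8$. The uniform density on $B_\rho$ is at most $C\rho^{-n}$ times a fixed $K$-bi-invariant probability density. Hence $|f_1|$ is bounded pointwise by a $K$-invariant function of norm at most $C\rho^{-n}$. By (S2),
\[
|\langle\lambda(z)f,f\rangle|\le\tfrac14+C\rho^{-2n}e^{-cd(z)} .
\]
Therefore, with $C_2$ independent of $m$,
\begin{equation}\label{far}
|z|_f\ge1\qquad\text{whenever }d(z)\ge C_2\log2m .
\end{equation}

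Take $\zeta$ from Lemma \ref{lem.index} for our $u$. Since $\zeta\in\fr p$, we have $|\zeta|\le C$. The Gaussian density is bounded below on bounded sets. So there is $(g,g')$ in the unit ball such that both $x=x(g,g')$ and $x=x(g+\zeta,g')$ satisfy $\|\lambda(x)f-Af\|\le C\sqrt\eta$. Put
\[
z=x(g,g')^{-1}x(g+\zeta,g'),\qquad\text{so that}\qquad|z|_f\le C\sqrt\eta .
\]

Keep $m$ fixed and let $v\to\infty$. The driving path of $x(g,g')$ differs from $t\mapsto tu$ by $o(1)$ in H\"older norm. By (R3),
\[
z=\exp\bigl(\ve(Y+o(1))\bigr),\qquad Y=D_u\zeta,
\]
uniformly in all the data, since $u$ stays in a compact set. So, for fixed $s>0$, the distance from $z^{\lfloor s/\ve\rfloor}$ to $\exp(sY)$ tends to $0$ uniformly.

We have $\operatorname{tr}(\ad Y)^2=\cB(Y,Y)\ge1$, and the spectrum of $\ad Y$ is symmetric. Hence $\ad Y$ has an eigenvalue with real part at least $n^{-1/2}$. It follows that $d(\exp sY)\ge cs$, with $c$ independent of $m$.

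Take $s=C\log2m$ with $C$ large. For $v\ge v_0(m)$, \eqref{far} and subadditivity give
\[
1\le\bigl|z^{\lfloor s/\ve\rfloor}\bigr|_f\le Cs\sqrt\eta/\ve .
\]
Thus $\eta\ge c\ve^2/(\log2m)^2$. Since $f$ was an arbitrary unit vector, \eqref{gap} follows.
\end{proof}

\begin{thebibliography}{00}
\bibitem{baca} Bally, V.; Caramellino, L.; Riesz transform and integration by parts formulas for random variables. Stochastic Process. Appl. 121 (2011), 1332--1355.
\bibitem{bc} Baudoin, F.; Coutin, L.; Self-similarity and fractional Brownian motions on Lie groups. Electron. J. Probab. 13 (2008), 1120--1139.
\bibitem{bfo} Baudoin, F.; Feng, Q.; Ouyang, C.; Density of the signature process of fBm. Trans. Amer. Math. Soc. 373 (2020), 8583--8610.
\bibitem{bog} Bogachev, V. I.; {\it Gaussian measures.} American Mathematical Society, 1998.
\bibitem{cll} Cass, T.; Litterer, C.; Lyons, T.; Integrability and tail estimates for Gaussian rough differential equations. Ann. Probab. 41 (2013), 3026--3050.
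\bibitem{cdp} Chen, W.-K.; Dafnis, N.; Paouris, G.; Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. Adv. Math. 280 (2015), 643--689.
\bibitem{chh} Cowling, M.; Haagerup, U.; Howe, R.; Almost $L^2$ matrix coefficients. J. Reine Angew. Math. 387 (1988), 97--110.
\bibitem{ds} Dougall, R.; Sharp, R.; Anosov flows, growth rates on covers and group extensions of subshifts. Invent. Math. 223 (2021), 445--483.
\bibitem{fv} Friz, P.; Victoir, N.; {\it Multidimensional stochastic processes as rough paths.} Cambridge University Press, 2010.
\bibitem{got} Geng, X.; Ouyang, C.; Tindel, S.; Precise local estimates for differential equations driven by fractional Brownian motion: hypoelliptic case. Ann. Probab. 50 (2022), 649--687.
\bibitem{gor} Gordin, M. I.; The central limit theorem for stationary processes. Dokl. Akad. Nauk SSSR 188 (1969), 739--741.
\bibitem{hai} Hairer, M.; Ergodicity of stochastic differential equations driven by fractional Brownian motion. Ann. Probab. 33 (2005), 703--758.
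\bibitem{hc} Harish-Chandra; Discrete series for semisimple Lie groups II. Acta Math. 116 (1966), 1--111.
\bibitem{ina} Inahama, Y.; Fractional diffusion bridges. Preprint, arXiv:2512.01197.
\bibitem{kes} Kesten, H.; Full Banach mean values on countable groups. Math. Scand. 7 (1959), 146--156.
\bibitem{kn} Knapp, A. W.; {\it Lie groups beyond an introduction.} Second edition. Birkh\"auser, 2002.
\bibitem{mr} Monrad, D.; Rootz\'en, H.; Small values of Gaussian processes and functional laws of the iterated logarithm. Probab. Theory Related Fields 101 (1995), 173--192.
\bibitem{pat} Paterson, A. L. T.; {\it Amenability.} American Mathematical Society, 1988.
\bibitem{roy} Royen, T.; A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. Far East J. Theor. Stat. 48 (2014), 139--145.
\bibitem{sta} Stadlbauer, M.; An extension of Kesten's criterion for amenability to topological Markov chains. Adv. Math. 235 (2013), 450--468.
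\bibitem{var1} Varopoulos, N. Th.; Diffusion on Lie groups. Canad. J. Math. 46 (1994), 438--448.
\bibitem{var2} Varopoulos, N. Th.; Analysis on Lie groups. Rev. Mat. Iberoamericana 12 (1996), 791--917.
\end{thebibliography}
\end{document}
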